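# Sharp σ₂ inequalities on three-manifolds and uniqueness in the σₖ-Yamabe problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two sharp inequalities, conjectured by Ge and Wang, for the total σ₂-curvature of closed three-manifolds with positive scalar curvature. They were known only for locally conformally flat metrics. We also determine all pairs (n,k), n ≥ 3, for which solutions of the σₖ-Yamabe problem are unique outside the round conformal class. They are (4,2), due to Gursky and Streets, and (3,2). The main tools are two variants of Andrews' Poincaré inequality.

## 1. Introduction

All manifolds are smooth, closed and connected. For n ≥ 3 let
$$A=\frac1{n-2}\Big(\mathrm{Ric}-\frac{R}{2(n-1)}g\Big)$$
be the Schouten tensor, and let $\sigma_k(g)$ be the k-th elementary symmetric function of its eigenvalues. The metric is *k-admissible* if $A$ lies in the cone $\Gamma_k^+=\{\sigma_1,\dots,\sigma_k>0\}$. The σₖ-Yamabe problem asks for a k-admissible metric with constant $\sigma_k$ in a given conformal class. In dimension three, "admissible" means 2-admissible, and we write
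$$V=\mathrm{Vol}(M,g),\qquad F_1=\int_M\sigma_1\,dV,\qquad F_2=\int_M\sigma_2\,dV .$$

### Sharp inequalities

Ge and Wang [GW, Conjectures 3 and 4] conjectured that the round sphere maximizes the scale-invariant quantities $F_1F_2$ and $V^{1/3}F_2$ among three-manifolds with $R>0$.

The best previous result is due to Ge, Wang and Wei [GWW]. Extending Guan and Wang [GuW], they proved both conjectures for locally conformally flat metrics. They list the general case as open, and note that it is not even known whether these quantities are bounded above on a fixed conformal class. They also show that $V^{1/3}F_2$ is unbounded without the assumption $R>0$. Under the *pointwise* hypothesis $\sigma_2\ge 3/4$ on an admissible metric, a sharp volume bound was proved by Gursky and Viaclovsky [GV1].

We prove both conjectures. They are trivial when $F_2\le0$.

**Theorem A.** *Let $(M^3,g)$ satisfy $R>0$ and $F_2>0$. Then $\pi_1(M)$ is finite and, with $\omega=2\pi^2/|\pi_1(M)|$,*
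$$V^{1/3}F_2\le \tfrac34\,\omega^{4/3},\qquad F_1F_2\le\tfrac98\,\omega^2 .$$
*Equality holds in either inequality if and only if $g$ has constant sectional curvature.*

The finiteness of $\pi_1$ was known [GLW, CD].

### Uniqueness

Gursky and Streets [GS1] proved that for $(n,k)=(4,2)$ the solution of the σₖ-Yamabe problem is unique up to scaling, unless the manifold is conformal to the round sphere. For $2k<n$, uniqueness fails on $S^1\times S^{n-1}$, by Schoen [Sc] for $k=1$ and Viaclovsky [V] in general. Those examples are unavailable for $2k\ge n$, where admissibility forces positive Ricci curvature. Uniqueness is also known in special classes, such as non-round positive Einstein classes for $k=2$ [W]. To my knowledge the question for general conformal classes was open for every pair with $2k\ge n$ other than (4,2).

**Theorem B.** *Let $(M^3,g)$ be admissible and not conformal to the round sphere. Up to scaling, $[g]$ contains exactly one metric of constant $\sigma_2$. Up to scaling, this metric is the unique maximizer of $V^{1/3}F_2$ among metrics in $[g]$ with $R>0$.*

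Existence in Theorem B is due to Gursky and Viaclovsky [GV2]. Uniqueness and maximality are new.

**Theorem C.** *Let $3\le k\le n$ and $N\ge2$. Let $M=S^3$ if $n=3$, and $M=S^2\times S^{n-2}$ if $n\ge4$. Some non-round conformal class on $M$ contains $N$ metrics with positive definite Schouten tensor, $\sigma_k=1$, and pairwise different volumes.*

Together with [GS1, Sc, V], these theorems settle every pair.

**Corollary.** *Let $n\ge3$ and $1\le k\le n$. Solutions of the σₖ-Yamabe problem are unique up to scaling in every non-round conformal class if and only if $(n,k)=(3,2)$ or $(4,2)$.*

### Method

Our starting point is the idea of Gursky and Streets [GS1, GS2]. When $n=2k$, they compare the Newton tensor pointwise with $\mathrm{Ric}^{-1}$, and so turn Andrews' inequality
$$\frac{n}{n-1}\int (f-\bar f)^2\le\int \mathrm{Ric}^{-1}(\nabla f,\nabla f)\qquad(\mathrm{Ric}>0)$$
into convexity of a functional, in analogy with Kähler geometry. Here and below a bar denotes the mean value.

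For $(n,k)=(3,2)$ the direct comparison loses a factor 3/4. Section 3 removes this loss by changing the auxiliary equation in Andrews' proof. It also gives a version of Andrews' inequality for tensors. The tensor version yields a new monotone quantity for the Ricci flow (Section 4). The scalar version lets us run a continuity argument modelled on Bando and Mabuchi [BM] (Section 5). Section 6 combines the two. Section 7 proves Theorem C and is independent of the rest.

## 2. Preliminaries

In Sections 2–6 the dimension is three. For a symmetric 2-tensor $H$ put $T(H)=\sigma_1(H)g-H$. The tensor $T=T(A)$ is divergence free by the Bianchi identity, and $\mathrm{Ric}=A+\sigma_1g$.

Where $R>0$, write
$$A=a(g+y),\qquad \operatorname{tr}y=0,\qquad |y|^2=6r^2,\qquad \operatorname{tr}y^3=6b,$$
with $r\ge0$. The eigenvalues of $y$ lie in $[-2r,2r]$, and $|b|\le r^3$. Moreover $R=12a$ and
$$\sigma_1=3a,\qquad\sigma_2=3a^2(1-r^2),\qquad\sigma_3=a^3(1-3r^2+2b),\tag{2.1}$$
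$$T=a(2g-y),\qquad \mathrm{Ric}=a(4g+y).\tag{2.2}$$
Admissibility means $r<1$. It implies $T>0$, $\mathrm{Ric}>0$ and $A+\frac13\sigma_1g>0$. We always have $\sigma_1^2\ge3\sigma_2$.

The metric $g_u=e^{-2u}g$ has Schouten tensor
$$A_u=A+\nabla^2u+du\otimes du-\tfrac12|\nabla u|^2g .$$
Put $\sigma_j[u]=\sigma_j(g^{-1}A_u)=e^{-2ju}\sigma_j(g_u)$. Let $L_u=\operatorname{div}(T\nabla\,\cdot)$, computed in the metric $g_u$. The variation of $A_u$ is the $g_u$-Hessian of $\dot u$, so the variation of $\sigma_2[u]$ is $e^{-4u}L_u\dot u$. Also
$$F_1(g_u)=\int\big(2|\nabla w|^2+\sigma_1(g)w^2\big)dV_g,\qquad w=e^{-u/2}.\tag{2.3}$$
It follows that
$$\dot F_1=-\int\sigma_1[u]e^{-u}\dot u\,dV_g,\qquad \dot F_2=\int\sigma_2[u]e^{u}\dot u\,dV_g .\tag{2.4}$$

We use the following known results.

**Existence** [GV2]. If $(M^3,g)$ is admissible and not conformal to the round sphere, then $[g]$ contains an admissible metric with $\sigma_2=3/4$.

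**Estimates** [C, Theorem 1(a)]. Suppose $A_u+cg\in\Gamma_2^+$ and $\sigma_2(A_u+cg)^{1/2}=f(x,u)$, with $c$ constant. Then $|\nabla u|^2+|\nabla^2u|\le C$. Here $C$ depends only on $g$, a bound for $|c|$, and bounds for $f$ and its first two derivatives along the graph of $u$. It does not depend on $\inf f$. If $f$ also has a positive lower bound, the Evans–Krylov and Schauder theories give higher estimates.

**Ricci flow** [H1, H2]. On a three-manifold with $\mathrm{Ric}>0$, the Ricci flow converges after rescaling to a metric of constant positive curvature. A closed convex $O(3)$-invariant set of curvature tensors is preserved by the flow if it is preserved by the reaction ODE.

## 3. Two inequalities of Andrews type

Both use the integrated Bochner formula
$$\int\mathrm{Ric}(\nabla\varphi,\nabla\varphi)=2\int\sigma_2(\nabla^2\varphi)=\int\Big(\tfrac23(\Delta\varphi)^2-|(\nabla^2\varphi)^\circ|^2\Big),\tag{3.1}$$
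where $^\circ$ denotes the trace-free part.

**Proposition 3.1.** *If $g$ is admissible and $\sigma_2\ge3/4$, then*
$$\int T(\nabla f,\nabla f)\ge3\int(f-\bar f)^2$$
*for all smooth $f$. Equality for a nonconstant $f$ forces $(M,g)$ to be the unit sphere.*

*Proof.* Let $Z=\frac38g+\frac14A$ and $S=T(Z)=\frac14(3g+T)$. Then $S$ is positive definite and divergence free. We first prove two pointwise inequalities.

Let $a_i$ be the eigenvalues of $A$. In the first eigendirection, $T$ has eigenvalue $t=a_2+a_3>0$ and Ric has eigenvalue $2a_1+t$. Since $\frac34\le\sigma_2\le a_1t+t^2/4$,
$$2a_1+t\ge\frac{3+t^2}{2t}=\frac{(3+t)^2+3(t-1)^2}{8t}.$$
The same holds in the other eigendirections, so
$$\mathrm{Ric}\ge2\,ST^{-1}S.\tag{3.2}$$

Next, $\sigma_1\ge3/2$ gives
$$\sigma_2(Z)=\tfrac{27}{64}+\tfrac3{16}\sigma_1+\tfrac1{16}\sigma_2\ge\tfrac34,$$
with equality only where $A=g/2$. The quadratic form $\sigma_2$ has Lorentzian signature. Its reverse Cauchy–Schwarz inequality gives, for every symmetric $H$,
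$$\sigma_2(H)\le\frac{\langle S,H\rangle^2}{4\sigma_2(Z)}\le\frac13\langle S,H\rangle^2.\tag{3.3}$$

Now assume $\bar f=0$. Solve $\operatorname{div}(S\nabla\varphi)=\langle S,\nabla^2\varphi\rangle=-f$ and put $X=S\nabla\varphi$. By (3.1)–(3.3),
$$\int T^{-1}(X,X)\le\frac12\int\mathrm{Ric}(\nabla\varphi,\nabla\varphi)=\int\sigma_2(\nabla^2\varphi)\le\frac13\int f^2 .$$
Therefore
$$\int f^2=\int\langle\nabla f,X\rangle\le\Big(\int T(\nabla f,\nabla f)\Big)^{1/2}\Big(\frac13\int f^2\Big)^{1/2},$$
which is the inequality.

If equality holds with $f\not\equiv0$, then $\operatorname{div}(T\nabla f)=-3f$, and $A=g/2$ wherever $f\ne0$. That set is dense by unique continuation. So $g$ has curvature one and $\Delta f=-3f$. The equality case of the Lichnerowicz–Obata theorem finishes the proof. ∎

The next inequality is Andrews' when $P$ is a multiple of $g$. For $P=T$ it is the almost-Schur lemma of De Lellis and Topping [DT].

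**Proposition 3.2.** *Suppose $\mathrm{Ric}>0$. For a symmetric 2-tensor $P$ with $\nu=\frac13\operatorname{tr}P$,*
$$\int(\nu-\bar\nu)^2\le\frac23\int\Big(|P^\circ|^2+\mathrm{Ric}^{-1}(\operatorname{div}P,\operatorname{div}P)\Big).$$

*Proof.* Solve $\Delta\varphi=\nu-\bar\nu$. Then
$$\int(\nu-\bar\nu)^2=\int\langle P-P^\circ,\nabla^2\varphi\rangle=-\int\Big(\langle\operatorname{div}P,\nabla\varphi\rangle+\langle P^\circ,(\nabla^2\varphi)^\circ\rangle\Big).$$
By (3.1), $\int\big(\mathrm{Ric}(\nabla\varphi,\nabla\varphi)+|(\nabla^2\varphi)^\circ|^2\big)=\frac23\int(\nu-\bar\nu)^2$. Apply Cauchy–Schwarz. ∎

## 4. A monotone quantity for the Ricci flow

Define
$$\kappa=\frac{\sigma_2}{\sigma_1}=a(1-r^2),\qquad \phi=\tfrac23a+\tfrac13\kappa=a\Big(1-\frac{r^2}3\Big),\qquad \Psi=V^{-1/3}\int\phi\,dV .$$
The quantity $\Psi$ is scale invariant.

**Theorem 4.1.** *Along the Ricci flow starting at an admissible metric $g$, $\Psi$ is nondecreasing. Consequently $\Psi(g)\le\frac12\omega^{2/3}$, with equality if and only if $g$ has constant curvature.*

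*Proof.* **Step 1: evolution.** The eigenvalues $K_i=\sigma_1-a_i$ of $T$ are the principal sectional curvatures. Hamilton's reaction ODE is $K_1'=2(K_1^2+K_2K_3)$, and cyclically. Using $\sigma_1'=\frac12\sum K_i'$ and $\sigma_2'=\sum a_iK_i'$, we get
$$\sigma_1'=3\sigma_1^2-\sigma_2,\qquad \sigma_2'=2(\sigma_1^3-\sigma_1\sigma_2+6\sigma_3).$$
By (2.1),
$$a'=a^2(8+r^2),\qquad\sigma_2'=6a^3(8-3r^2+4b),\qquad\kappa'=a^2(8+r^2+8b+r^4).$$
At $r=1$ we have $\sigma_2'\ge6a^3>0$. So the closed convex cone $\overline{\Gamma_2^+}$ is preserved. Since $R>0$ is preserved too, $a>0$ and $r\le1$ along the flow.

We have $\phi=a-|A^\circ|^2/(18a)$. The Hessian of $|A^\circ|^2/a$, as a function of $A$, takes the value $2a|\nabla y|^2$ on $\nabla A$. Hence
$$(\partial_t-\Delta)\phi=\frac a9|\nabla y|^2+a^2\Big(8+r^2+\frac83b+\frac13r^4\Big).$$
Since $\partial_t\,dV=-12a\,dV$, we obtain
$$V^{1/3}\frac{d\Psi}{dt}=\int\Big(\frac a9|\nabla y|^2+\frac{a^2}3(11r^2+8b+r^4)\Big)-4\int(a-\bar a)(\phi-\bar\phi).\tag{4.1}$$

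**Step 2: the nonlocal term.** Put $\nu=a+\phi$, so that $4(a-\bar a)(\phi-\bar\phi)\le(\nu-\bar\nu)^2$. Let
$$U=\frac{T}{2a}=g-\frac y2,\qquad P=\frac{2a}3(4U-U^2)=\frac{2a}3\Big(3g-y-\frac{y^2}4\Big).$$
Then $\frac13\operatorname{tr}P=\nu$. Since $\operatorname{tr}y^4=18r^4$, we have $|(y^2)^\circ|^2=6r^4$, and so
$$\frac23|P^\circ|^2=\frac{a^2}9(16r^2+8b+r^4).\tag{4.2}$$

Because $\operatorname{div}(aU)=0$, in an orthonormal eigenbasis of $U$ at a point,
$$(\operatorname{div}P)_i=\frac a3\sum_jU_j\,\nabla_jy_{ji}.$$
Set $D_i=\frac32(\nabla_iy_{ii})^2+2\sum_{j\ne i}(\nabla_jy_{ji})^2$. Each $\nabla_jy$ is symmetric and trace free, so $\sum_iD_i\le|\nabla y|^2$. Also $0\le U_i\le2$ and $|U|^2=3+\frac32r^2\le\frac92$. Cauchy–Schwarz gives
$$\Big(\sum_jU_j\nabla_jy_{ji}\Big)^2\le\Big(\frac16U_i^2+\frac12|U|^2\Big)D_i\le\frac{35}{12}D_i\le3D_i .$$
By (2.2), $\mathrm{Ric}\ge2ag$. Therefore
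$$\frac23\mathrm{Ric}^{-1}(\operatorname{div}P,\operatorname{div}P)\le\frac a9|\nabla y|^2.\tag{4.3}$$

**Step 3: conclusion.** Combine (4.1)–(4.3) with Proposition 3.2, and use $|b|\le r^3\le r^2$:
$$V^{1/3}\frac{d\Psi}{dt}\ge\frac19\int a^2(17r^2+16b+2r^4)\ge\frac19\int a^2r^2\ge0 .$$
By Hamilton's theorem, $\Psi$ tends to its value at a metric of curvature one, which is $\frac12\omega^{2/3}$. If $\Psi(g)$ already has this value, then $r\equiv0$. So $g$ is Einstein, hence of constant curvature. ∎

**Corollary 4.2.** *Let $g$ be admissible. Then:*

(a) $F_1\le\frac94\omega^{2/3}V^{1/3}$.

(b) $F_1^2\int\kappa\,dV\le\frac98\omega^2V$.

(c) *If $\sigma_2=3/4$, then $V\le\omega$.*

*Equality in (b) or (c) forces constant curvature.*

*Proof.* For (a), use $\phi\ge\frac29\sigma_1$. For (b), the AM–GM inequality gives $\int\phi\ge(F_1/3)^{2/3}(\int\kappa)^{1/3}$. For (c), $a\ge\kappa$ gives $\phi\ge(a\kappa)^{1/2}=(\sigma_2/3)^{1/2}=\frac12$. ∎

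The inequality in (c) is the volume bound of [GV1].

## 5. The continuity path

**Proposition 5.1.** *Let $g$ be admissible and not conformal to the round sphere. Then $[g]$ contains exactly one admissible metric $g_*$ with $\sigma_2=3/4$, and $(V^{1/3}F_2)(g)\le(V^{1/3}F_2)(g_*)$.*

*Proof.* Put $\psi=\sigma_2(g)>0$. Consider admissible solutions of
$$\sigma_2[u]=\tfrac34e^{-4u}+s\psi,\qquad0\le s<1.\tag{5.1}$$
Start from any solution at $s=0$; one exists by [GV2]. Constants below may depend on this solution, but not on $s$.

**Step 1: openness.** A solution of (5.1) has $\sigma_2(g_u)\ge3/4$. The linearized operator is $e^{-4u}(L_u+3)$. By Proposition 3.1 the nonzero eigenvalues of $-L_u$ exceed 3, so this operator is invertible. The solution therefore extends to a locally unique smooth path $u_s$ on a maximal interval $[0,s_*)$, with $s_*\le1$.

**Step 2: monotonicity.** Differentiating (5.1) gives $(L_u+3)\dot u=\psi e^{4u}$. Put
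$$V=\mathrm{Vol}(g_u),\qquad m=\int\psi e^u\,dV_g=\int\psi e^{4u}\,dV_{g_u}.$$
Integration gives $m=3\int\dot u\,dV_{g_u}=-\dot V$. By Proposition 3.1,
$$\dot m=\int\dot u\,(L_u+3)\dot u\,dV_{g_u}\le\frac3V\Big(\int\dot u\,dV_{g_u}\Big)^2=\frac{m^2}{3V}.$$
So $V$ and $V^{1/3}m$ are both nonincreasing. Since $F_2=\frac34V+sm$,
$$\frac d{ds}\big(V^{1/3}F_2\big)=s\,\frac d{ds}\big(V^{1/3}m\big)\le0.\tag{5.2}$$

**Step 3: oscillation bound.** All derivatives and integrals now refer to $g$. Admissibility gives $2A_u(\nabla u,\nabla u)+\sigma_1[u]|\nabla u|^2\ge0$. Expanding,
$$\operatorname{div}(|\nabla u|^2\nabla u)+\tfrac12|\nabla u|^4+C|\nabla u|^2\ge0 .$$
Multiply by $e^u$ and integrate. This gives $\int e^u|\nabla u|^4\le C\int e^u|\nabla u|^2$, and hence $\int e^u|\nabla u|^4\le C\int e^u$.

Thus $w=e^{(u-\max u)/4}$ is bounded in $W^{1,4}$, and so in $C^{1/4}$. As $\max w=1$, we have $\int w^4\ge c>0$. The bound on $V^{1/3}m$ says that $(\int w^{-12})^{1/3}\int w^4\le C$. If $w$ attains its minimum at $x_0$, it follows that
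$$\int\big(w(x_0)+C\,d(x,x_0)^{1/4}\big)^{-12}dV_g\le\int w^{-12}dV_g\le C .$$
The left side diverges as $w(x_0)\to0$, because the dimension is three. Hence $\operatorname{osc}u\le C$.

**Step 4: closedness.** We have $A_u\ge A$ at a minimum of $u$, and $A_u\le A$ at a maximum. Evaluating (5.1) at these points and using Step 3 gives
$$C^{-1}(1-s)\le e^{-4u}\le C(1-s)\quad\text{on }M.\tag{5.3}$$
The right side of (5.1) therefore lies between two positive constants. By the estimates of Section 2, $v_s=u_s-\bar u_s$ is bounded in every $C^j$. By (5.3), $\bar u_s$ stays bounded while $s$ stays away from 1. Hence $s_*=1$.

**Step 5: the endpoint.** Any subsequential limit $v$ of $v_s$ as $s\to1$ is admissible and satisfies $\sigma_2[v]=\sigma_2[0]$. Equivalently,
$$\langle T(A_v+A),A_v-A\rangle=0.$$
This is an elliptic equation for $v$ with no zeroth-order term. By the strong maximum principle $v$ is constant, so $v=0$. Thus $v_s\to0$ smoothly, and (5.2) gives the inequality in the proposition.

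For uniqueness, put $\tau_s=\frac34e^{-4\bar u_s}$. Then $(v_s,\tau_s,s)$ tends to $(0,0,1)$ and solves
$$\sigma_2[v]-\tau e^{-4v}-s\psi=0,\qquad\bar v=0 .$$
At $(0,0,1)$ the derivative in $(v,\tau)$ is $(f,c)\mapsto L_0f-c$. This is an isomorphism from $\{f\in C^{2,\alpha}:\bar f=0\}\times\mathbb R$ onto $C^\alpha$. So the paths starting from any two solutions at $s=0$ coincide for $s$ near 1. The set where they coincide is closed, and it is open by Step 1. They therefore coincide at $s=0$. ∎

Proposition 5.1 and Corollary 4.2(c) give
$$V^{1/3}F_2\le\tfrac34\omega^{4/3}\quad\text{for every admissible metric.}\tag{5.4}$$
The round conformal class is included by continuity, since its admissible metrics are smooth limits of admissible metrics that are not conformally flat.

## 6. Proofs of Theorems A and B

The following lemma enlarges a metric so as to raise the lower bound for $\sigma_2/\sigma_1$, with a controlled loss in $F_2$. The equation is of the type studied in [GLW]. The large exponent imitates Berman's approximation of envelopes [B].

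**Lemma 6.1.** *Let $R_g>0$ and $\eta>0$. There are $t_0<0$, $t_*\in(t_0,\infty]$, and a smooth decreasing family $u_t$, $t_0\le t<t_*$, with $u_{t_0}=0$, such that $g_t=e^{-2u_t}g$ has these properties:*

(i) $\sigma_1[u_t]>0$ *and* $\sigma_2[u_t]>t\,\sigma_1[u_t]$.

(ii) *$F_1(g_t)$ is increasing and, with $t_+=\max(t,0)$,*
$$F_2(g_t)\ge F_2(g)-\eta-t_+\big(F_1(g_t)-F_1(g)\big).$$

(iii) *If $t_*<\infty$, then $F_1(g_t)\to\infty$ as $t\to t_*$.*

(iv) *If $F_2(g)>\eta$, then $t_*>0$.*

*Proof.* Choose $t_0<0$ with $\psi:=\sigma_2(g)-t_0\sigma_1(g)>0$. Choose $p>0$ with $\int\psi\le(p+1)\eta$. Consider
$$\sigma_2[u]-t\,\sigma_1[u]=\psi e^{pu},\qquad\sigma_1[u]>0,\tag{6.1}$$
which $u=0$ solves at $t=t_0$.

For a solution, $W=A_u-\frac t2g$ satisfies $\sigma_2(W)=\frac34t^2+\psi e^{pu}$. Also $\sigma_1(W)>0$. This is clear for $t\le0$, and for $t>0$ it follows from $\sigma_1[u]\ge3\sigma_2[u]/\sigma_1[u]>3t$. So $W\in\Gamma_2^+$.

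The linearization $\mathcal L$ of (6.1) is thus elliptic, with zeroth-order coefficient $-p\psi e^{pu}<0$. It is invertible, and we obtain a maximal smooth path $u_t$ satisfying (i). Since $\mathcal L\dot u=\sigma_1[u]>0$, the maximum principle gives $\dot u<0$. In particular $u_t\le0$.

By (2.4), $\dot F_1>0$. Using $e^u\le e^{-u}$,
$$\dot F_2=t\int\sigma_1[u]e^u\dot u+\int\psi e^{(p+1)u}\dot u\ \ge\ -t_+\dot F_1+\frac1{p+1}\frac d{dt}\int\psi e^{(p+1)u}.$$
Integration gives (ii).

Suppose $t_*<\infty$. Since $u_t\le0$, the estimates of Section 2 bound $\nabla u_t$ and $\nabla^2u_t$. If $\max u_t$ stayed bounded below, $u_t$ would converge smoothly as $t\to t_*$. The limit would still have $\sigma_1>0$, since $\sigma_1=0$ forces $\sigma_2\le0$, contrary to the equation. The path would then extend. Hence $\max u_t\to-\infty$, and (2.3) gives (iii).

Finally, if $t_*\le0$, then (ii) and (6.1) give
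$$F_2(g)-\eta\le F_2(g_t)\le\int\psi e^{(p+1)u_t}\to0.$$
This proves (iv). ∎

Taking $t=0$ gives the following reduction.

(∗) *If $R_g>0$ and $0<\eta<F_2(g)$, there is an admissible $\hat g\in[g]$ with $V(\hat g)\ge V(g)$, $F_1(\hat g)\ge F_1(g)$ and $F_2(\hat g)\ge F_2(g)-\eta$.*

**Proof of Theorem B.** Suppose $g_u$ has constant $\sigma_2$. At a minimum of $u$ we have $A_u\ge A$, so $A_u\in\Gamma_2^+$ there. The constant is therefore positive. Hence $\sigma_1(g_u)$ never vanishes, and $g_u$ is admissible. Uniqueness now follows from Proposition 5.1.

By (∗) and Proposition 5.1, applied with $\hat g$ as background, $g_*$ maximizes $V^{1/3}F_2$ among conformal metrics with $R>0$. These metrics form an open set, so by (2.4) every maximizer has constant $\sigma_2$. ∎

**Proof of Theorem A.** By (∗), $M$ carries a metric with $\mathrm{Ric}>0$, so $\pi_1(M)$ is finite. The first inequality follows from (∗) and (5.4).

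Let $Y>0$ be the supremum of $F_1F_2$ over metrics in $[g]$ with $R>0$. By (∗), (5.4) and Corollary 4.2(a), $Y$ is finite. Fix a small $\delta>0$ and put
$$\lambda=(1-\delta)Y,\qquad \eta=Y\delta^3/5.$$
Replace $g$ by a conformal metric with $R>0$, $F_1(g)=1$ and $F_2(g)>Y-\eta$. Apply Lemma 6.1 and put $z(t)=F_1(g_t)-1\ge0$.

For $t\le\lambda$ in the interval of existence, (ii) gives $Y\ge(1+z)(Y-2\eta-\lambda z)$. That is,
$$Yz\big(\delta-(1-\delta)z\big)\le2\eta(1+z).$$
This fails at $z=\delta$. Since $z(t_0)=0$, continuity gives $z<\delta$ for all such $t$. By (iii), $t_*>\lambda$. The metric $g_\lambda$ is admissible by (i).

We next show that $g_\lambda$ has almost the same volume as $g$. Let $w=e^{-u_\lambda/2}\ge1$, and let $\mathcal Q$ be the quadratic form in (2.3). The Yamabe constant of $[g]$ is positive. So there is $c>0$, depending only on $[g]$, with
$$c\,\|w-1\|_{L^6(g)}^2\le\mathcal Q(w-1)\le\mathcal Q(w)-\mathcal Q(1)<\delta .$$
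Corollary 4.2(a) gives $1\le F_1(g_\lambda)\le\frac94\omega^{2/3}\|w\|_{L^6(g)}^2$. By the triangle inequality,
$$V(g)\ge(1-C\sqrt\delta)^6\,V(g_\lambda),$$
with $C$ depending only on $[g]$.

By (i), $\kappa(g_\lambda)>\lambda e^{2u_\lambda}$. Hence
$$\int\kappa(g_\lambda)\,dV_{g_\lambda}\ge\lambda\int e^{-u_\lambda}dV_g\ge\lambda V(g).$$
Corollary 4.2(b), applied to $g_\lambda$, now yields
$$(1-\delta)(1-C\sqrt\delta)^6\,Y\le\tfrac98\omega^2 .$$
Letting $\delta\to0$ proves the second inequality.

It remains to treat equality. A metric attaining equality is a critical point in its conformal class. For the first inequality, (2.4) shows that $\sigma_2$ is a positive constant, and after scaling equality holds in Corollary 4.2(c). For the second, (2.4) shows that $\kappa\equiv F_2/F_1>0$, and equality holds in Corollary 4.2(b). In both cases the curvature is constant. The converse is immediate. ∎

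## 7. Nonuniqueness for k ≥ 3

We use metrics fibred over $S^2$ whose Schouten tensor is almost zero along the fibres. In the limit, the σₖ equation becomes a logarithmic Schrödinger equation with a freely chosen potential. The familiar deep-well construction then gives many solutions.

**Lemma 7.1.** *Let $\lambda>0$ and $N\ge2$. On the round $\mathbb{RP}^2$ put*
$$\Phi(w)=\Delta w+|\nabla w|^2+\lambda w .$$
*There are smooth functions $Q,w_1,\dots,w_N$ such that $\Phi(w_j)=Q$, each linearization $D\Phi(w_j)$ is invertible, and the numbers $\int w_j$ are pairwise different.*

*Proof.* **Step 1: many solutions.** On the set $\{\varphi\in H^1:\|\varphi\|_2=1\}$ consider
$$E_Q(\varphi)=\int\Big(|\nabla\varphi|^2+Q\varphi^2-\frac\lambda2\varphi^2\log\varphi^2\Big).$$
The Jensen and Sobolev inequalities give $\int\varphi^2\log\varphi^2\le C+2\log(1+\|\nabla\varphi\|_2^2)$. So $E_Q$ is coercive. It is also weakly lower semicontinuous.

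Choose disjoint congruent closed discs $D_1,\dots,D_N$, and a smooth $q\ge0$ vanishing exactly on their union. Let $\mu$ be the infimum of $E_0$ over unit vectors in $H_0^1(D_j)$; it does not depend on $j$. The sets
$$\mathcal A_j=\Big\{\varphi:\|\varphi\|_2=1,\ \int_{D_j}\varphi^2\ge\tfrac23\Big\}$$
are disjoint and weakly closed. Also $\inf_{\mathcal A_j}E_{\Lambda q}\le\mu$ for every $\Lambda>0$.

Put $\delta=\frac\lambda6\log\frac32$. We claim that, for large $\Lambda$, $E_{\Lambda q}(\varphi)>\mu+\delta$ whenever $\int_{D_j}\varphi^2=\frac23$. Otherwise a weak limit as $\Lambda\to\infty$ gives a unit vector $\varphi$ that vanishes outside the discs and has $E_0(\varphi)\le\mu+\delta$. Its masses $m_i=\int_{D_i}\varphi^2$ satisfy $m_j=\frac23$. Scaling on each disc gives
$$E_0(\varphi)\ge\mu-\frac\lambda2\sum_im_i\log m_i\ge\mu+2\delta,$$
a contradiction.

Fix such a $\Lambda$, and let $Q\in H^2$ satisfy $\|Q-\Lambda q\|_\infty<\delta/2$. Then $E_Q$ has a nonnegative minimizer $\varphi_j$ on $\mathcal A_j$, and $\int_{D_j}\varphi_j^2>\frac23$. So for some constant $c_j$,
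$$-\Delta\varphi_j+Q\varphi_j-\lambda\varphi_j\log\varphi_j=c_j\varphi_j .$$
By elliptic regularity $\varphi_j\in C^2$. It is positive by Vázquez's maximum principle [Va], applied in isothermal coordinates. That principle applies because $\Delta\varphi_j\le\beta(\varphi_j)$ for the increasing function $\beta(s)=Cs(1+|\log s|)$, and $\int_0^1(s\beta(s))^{-1/2}ds=\infty$. The functions $w_j=\log\varphi_j+c_j/\lambda$ are $N$ distinct $H^4$ solutions of $\Phi(w)=Q$.

**Step 2: nondegeneracy.** The map $\Phi:H^4\to H^2$ is smooth and Fredholm of index zero. Its regular values are dense by the Sard–Smale theorem, so we may take $Q$ to be one. By the inverse function theorem, the $N$ nondegenerate solutions persist under small changes of $Q$. We may therefore take $Q$, and hence each $w_j$, to be smooth.

**Step 3: different integrals.** The derivative of $\int w_j$ in a direction $\dot Q$ is $\int\zeta_j\dot Q$, where $\zeta_j$ solves the adjoint equation
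$$\Delta\zeta_j-2\operatorname{div}(\zeta_j\nabla w_j)+\lambda\zeta_j=1.\tag{7.1}$$
It suffices to show that the $\zeta_j$ are distinct, since a small generic smooth change of $Q$ then separates the integrals.

Suppose $\zeta_i=\zeta_j=\zeta$ with $i\ne j$. Put $f=w_i-w_j$, ordering the pair so that $\max f>0$. By (7.1), $\operatorname{div}(\zeta\nabla f)=0$, and so $\operatorname{div}(\zeta^2\nabla f)=-\zeta^2\Delta f$. At each maximum point of $f$ we have $\Delta f=-\lambda f<0$. Hence $\Delta f<0$ on $\{f>c\}$ for some $c<\max f$. Testing with $(f-c)_+$ gives
$$\int_{\{f>c\}}\zeta^2\big(|\nabla f|^2-(f-c)\Delta f\big)=0 .$$
So $\zeta$ vanishes on a nonempty open set, contradicting (7.1). ∎

**Proof of Theorem C.** **Step 1: background metrics.** Let $h$ be a metric on $S^2$ with Gauss curvature $K$.

For $n\ge4$, let $g$ be the product of $h$ with the round $S^{n-2}$ of Ricci curvature $2/n$. Put $\beta_0=1/n$.

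For $n=3$, let $g=\pi^*h+\theta^2$ on the Hopf bundle $\pi:S^3\to S^2$. Here $\theta$ is a constant multiple of a connection form, chosen so that $d\theta=\frac2{\sqrt5}\pi^*dA_h$. The Ricci tensor has vertical eigenvalue $\frac25$, horizontal eigenvalue $K-\frac25$, and no mixed part. Put $\beta_0=1/5$.

In both cases the vertical and horizontal eigenvalues of $A$ are
$$\alpha=\frac{1-K}{d},\qquad\beta=\beta_0+\frac{K-1}{n-1},\qquad\text{where }d=(n-1)(n-2).$$
For a function $u$ on $S^2$, the horizontal block of $A_u$ is
$$B=\beta h+\nabla_h^2u+du\otimes du-\tfrac12|\nabla u|_h^2\,h.$$
The vertical block is $\alpha_u=\alpha-\frac12|\nabla u|_h^2$ times the identity. The mixed block vanishes for $n\ge4$. For $n=3$ it is $\pm5^{-1/2}\,du\circ J$, where $J$ is rotation by a right angle. Thus
$$\sigma_k[u]=\tbinom{n-2}{k-2}\alpha_u^{k-2}\det B+\tbinom{n-2}{k-1}\alpha_u^{k-1}\operatorname{tr}B+\tbinom{n-2}{k}\alpha_u^k\qquad(n\ge4),$$
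$$\sigma_3[u]=\alpha_u\det B-\tfrac15B(\nabla u,\nabla u)\qquad(n=3).$$

**Step 2: the limit equation.** Let $h_0$ be the unit round metric, and let $\chi$ be a smooth antipodally even function, to be chosen. Set
$$h=(1-\varepsilon)^{-1}e^{2\varepsilon^2\chi}h_0,\qquad u=\varepsilon v,$$
with $v$ even. With derivatives taken in $h_0$,
$$\alpha_u=\frac\varepsilon d\Big(1+\varepsilon\Big[(\Delta+2)\chi-\frac d2|\nabla v|^2\Big]+O(\varepsilon^2)\Big),$$
$$\det B=\beta_0^2+\varepsilon\beta_0\Big(\Delta v-\frac2{n-1}\Big)+O(\varepsilon^2).$$
Put $c_0=\binom{n-2}{k-2}d^{2-k}\beta_0^2$. Then
$$e^{2k\varepsilon v}\sigma_k[\varepsilon v]=c_0\,\varepsilon^{k-2}\big(1+\varepsilon H(\varepsilon,v)\big).$$
Here $H$ maps even $C^{2,1/2}$ functions to even $C^{1/2}$ functions, and is smooth in $(\varepsilon,v)$ across $\varepsilon=0$. Moreover
$$H(0,v)=\beta_0^{-1}\Delta v-\gamma|\nabla v|^2+2kv+(k-2)(\Delta+2)\chi+c_1 .$$
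The constant $c_1$ depends only on $n$ and $k$. We have $\gamma=(k-2)d/2$ for $n\ge4$, and $\gamma=3$ for $n=3$. Since $k\ge3$, both $\gamma$ and $k-2$ are positive.

With $w=-\gamma\beta_0v$ and $\lambda=2k\beta_0$, the equation $H(0,v)=0$ becomes
$$\Phi(w)=\gamma\beta_0^2\big((k-2)(\Delta+2)\chi+c_1\big).$$
The operator $\Delta+2$ is invertible on even functions. So we can choose $\chi$ to make the right side equal to the function $Q$ of Lemma 7.1. This gives $N$ nondegenerate zeros $v_j$ of $H(0,\cdot)$ with different integrals.

**Step 3: perturbation.** The implicit function theorem gives zeros $v_j(\varepsilon)=v_j+O(\varepsilon)$ of $H(\varepsilon,\cdot)$. For small $\varepsilon>0$, the metrics $g_j=e^{-2\varepsilon v_j(\varepsilon)}g$ all have $\sigma_k=c_0\varepsilon^{k-2}$.

Their Schouten tensors are positive definite. Indeed $B>0$, and $\alpha_u>0$ when $n\ge4$, while the full determinant is positive when $n=3$. Elliptic regularity then shows that the $g_j$ are smooth.

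Up to a factor independent of $j$, the volume of $g_j$ is
$$4\pi-n\varepsilon\int_{S^2}v_j+O(\varepsilon^2).$$
These numbers are pairwise different for small $\varepsilon$. A common rescaling makes $\sigma_k=1$.

Finally, the conformal class is not round. For $n\ge4$ this is topological. For $n=3$, the metric $g$ converges as $\varepsilon\to0$, up to bundle automorphisms, to a non-round Berger metric, whose Cotton tensor is nonzero. ∎
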